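# Preduals of $H^\infty$ in several complex variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ando proved in 1978 that $H^\infty$ of the disc has only one isometric predual. We prove the same for the ball, the polydisc, every planar domain, every bounded domain with $C^2$ boundary, and all finite products of these. We also show that it fails for general domains: there is a bounded pseudoconvex $\Omega\subset\mathbb C^2$ such that $H^\infty(\Omega)$ has both a separable and a non-separable predual. The counterexample comes from a universality theorem. For every domain $U$ in a separable Banach space, $H^\infty(\mathbb D^2\times U)$ is isometrically isomorphic to $H^\infty(\Omega)$ for some pseudoconvex domain $\Omega\subset\mathbb D^2$.

## 1. Introduction

A *predual* of a Banach space $A$ is a closed subspace $Y\subset A^*$ such that the natural map $A\to Y^*$ is a surjective isometry. If there is exactly one, $A$ has a *strongly unique predual*. For a domain $\Omega\subset\mathbb C^n$, the closed span $G(\Omega)$ of the point evaluations is a separable predual of $H^\infty(\Omega)$ [Mu]. Is it the only one?

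### Previous results

Ando [An] proved that the answer is yes for the disc $\mathbb D$. Ravichandran and Yavuz [RY] extended this to finitely connected planar domains. There are operator-algebraic extensions by Ueda [Ue], Davidson and Wright [DW], and Kennedy and Yang [KY]. The last covers the Drury–Arveson multiplier algebra, which is a proper subalgebra of $H^\infty$ of the ball.

For $H^\infty$ of the ball itself, Clouâtre and Davidson [CD] extended the other half of Ando's theorem: the unit ball of the standard predual has no extreme points. Uniqueness *among preduals containing the point evaluations* holds in great generality; see [K2, SS]. The parallel problem for Lipschitz spaces was recently solved in [ACV].

To my knowledge, uniqueness was open for both the ball and the polydisc in dimension at least two, and no domain in $\mathbb C^n$ was known for which it fails.

### New results

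For $a\in\Omega$ put $M_a=\{f\in H^\infty(\Omega):f(a)=0\}$.

**Theorem A.** *Let $\Omega\subset\mathbb C^n$ be a domain. If the ideal $M_a$ is finitely generated for one point $a\in\Omega$, then $H^\infty(\Omega)$ has a strongly unique predual. This is the case whenever $\Omega$ is a finite product of planar domains and bounded domains with $C^2$ boundary.*

No pseudoconvexity is assumed in Theorem A.

**Theorem B.** *Let $U$ be a non-empty connected open subset of a separable complex Banach space $X$. There are a pseudoconvex Runge domain $\Omega\subset\mathbb D^2$ and a holomorphic map $\Phi:\Omega\to U$ such that*
$$C:H^\infty(\mathbb D^2\times U)\to H^\infty(\Omega),\qquad (Cg)(z)=g(z,\Phi(z)),$$
*is a surjective isometry. It is also a homeomorphism for the mixed topologies.*

**Theorem C.** *For every $n\ge2$ there is a bounded pseudoconvex domain $\Omega\subset\mathbb C^n$ such that $H^\infty(\Omega)$ has a non-separable predual. In particular it has two non-isomorphic preduals.*

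Thus Ando's theorem holds for all domains in $\mathbb C^n$ if and only if $n=1$. Theorem B also gives a bounded pseudoconvex domain in $\mathbb C^2$ whose $H^\infty$ fails the approximation property (Corollary 5.2).

A precursor of Theorem B is Sibony's pseudoconvex domain $\Omega\subsetneq\mathbb D^2$ with the same bounded holomorphic functions as $\mathbb D^2$ [Si]. Isomorphisms between the algebras of different infinite-dimensional domains appear in [CJM].

I do not decide uniqueness for arbitrary non-smooth convex domains, such as the unit ball of $2\times2$ matrices.

### Method

Kruse [K1] studies weighted composition operators and their semigroups in the mixed topology. There, continuity reduces to a norm bound together with local convergence, and limits can be identified pointwise. Each predual defines a mixed topology, so our question is whether the norm determines that topology.

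For Theorem A we use that multiplication operators are continuous in *every* such topology, and we divide by integrating the generator of the dilation semigroup. For Theorem B, compactness of the unit ball reduces holomorphy in infinitely many variables to finitely many approximate relations, which we realise by discs in $\mathbb C^2$. For Theorem C the rotation group transports $H^\infty$ between two different balls.

## 2. Preliminaries

Let $U$ be open in a complex Banach space. Write $\mathcal B(U)$ for the closed unit ball of $H^\infty(U)$. If $U$ contains the open ball of radius $r$ about $x$, the Schwarz lemma gives
$$|g(x')-g(x)|\le 2\|x'-x\|/r\qquad(g\in\mathcal B(U),\ x'\in U).\tag{1}$$
By Montel's theorem, $\mathcal B(U)$ is compact for pointwise convergence, which coincides on it with the compact-open topology.

The *mixed topology* $\gamma$ is the finest linear topology that agrees with the compact-open topology on norm-bounded sets. Its dual consists of the functionals that are pointwise continuous on $\mathcal B(U)$. This dual equals the closed span $G(U)$ of the evaluations $\delta_x$, and it is a predual of $H^\infty(U)$ [Mu]. By (1), $G(U)$ is separable if $U$ is.

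We use the theorems of Hartogs, Oka–Weil and Cartan [Hö]. We also use that a polynomially convex compact set has a basis of Stein neighbourhoods and a basis of polynomially convex compact neighbourhoods. Other cited results are stated where they are needed.

## 3. Proof of Theorem A

### 3.1. The criterion

Let $A=H^\infty(\Omega)$ and $\mathcal B=\mathcal B(\Omega)$. Let $Y$ be any predual of $A$, and put $\sigma=\sigma(A,Y)$. Closed balls are $\sigma$-compact.

The next lemma is a special case of the automatic weak\* continuity of multipliers, due to Blecher and Magajna [BM]. We give an elementary proof.

**Lemma 3.1.** *For $h\in A$, the map $f\mapsto hf$ is $\sigma$-continuous on bounded sets.*

*Proof.* Assume $\|h\|\le1/2$. By linearity and compactness it suffices to prove the following: if $f_\alpha\in\mathcal B$, $f_\alpha\to0$ and $hf_\alpha\to g$ in $\sigma$, then $g=0$.

Suppose $g\ne0$. Let $S\subset\mathbb C^2$ be the closure of $(g,h)(\Omega)$. Give $\mathbb C^2$ the inner product
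$$\langle w,w'\rangle=w_1\bar w_1'+\|g\|^2w_2\bar w_2',$$
and let $s\in S$ have maximal length. Then $|s_1|^2\ge\frac34\|g\|^2>0$. The polynomial
$$p(w)=\tfrac12\bigl(1+\langle w,s\rangle/\langle s,s\rangle\bigr)$$
satisfies $p(s)=1$ and $|p|<1$ on $S\setminus\{s\}$.

Fix $0<\varepsilon<|s_1|$. For large $N$, the function $u=p(g,h)^N\in\mathcal B$ satisfies $|u|\le\varepsilon$ wherever $|h-s_2|\ge\varepsilon$. Put $c=s_1/|s_1|$. Since $|h-s_2|\le1$,
$$\|cu+(h-s_2)f_\alpha\|\le1+\varepsilon .$$
Balls are $\sigma$-closed, so $\|cu+g\|\le1+\varepsilon$. Evaluating along points where $(g,h)\to s$ gives $\|cu+g\|\ge1+|s_1|$, a contradiction. ∎

Now suppose that $M_a=h_1A+\dots+h_NA$. For $k\ge1$ put $I_k=\sum_{|\beta|=k}h^\beta A$. Since $A=\mathbb C+M_a$, induction shows that $I_k$ has finite codimension. It is the range of the bounded operator
$$T:A^m\to A,\qquad T\bigl((f_\beta)_{|\beta|=k}\bigr)=\sum_\beta h^\beta f_\beta ,$$
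where $m$ is the number of these multi-indices. An operator range of finite codimension is closed. The open mapping theorem therefore gives $R>0$ with
$$I_k\cap\mathcal B=T(R\,\mathcal B^m)\cap\mathcal B .$$
This set is $\sigma$-compact by Lemma 3.1. By the Krein–Šmulian theorem, $I_k$ is $\sigma$-closed. Since its codimension is finite, every linear functional vanishing on it belongs to $Y$. In particular, $Y$ contains $f\mapsto\partial^\beta f(a)$ for all $|\beta|<k$.

As $k$ is arbitrary, $Y$ contains all Taylor coefficients at $a$. They separate the points of $A$ because $\Omega$ is connected. So they induce a Hausdorff topology on $\mathcal B$ that is coarser than both $\sigma$ and the compact-open topology. The last two are compact, so all three coincide.

By Krein–Šmulian again, $Y$ is the space of functionals that are continuous on $\mathcal B$ for this topology. Hence $Y=G(\Omega)$. This proves the first assertion of Theorem A.

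### 3.2. Domains satisfying the criterion

Call $a\in\Omega$ *good* if there are finitely many $h_j\in M_a$ and bounded linear operators $L_j$ on $H^\infty(\Omega)$ with
$$f-f(a)=\sum_jh_j\,L_jf\qquad(f\in H^\infty(\Omega)).$$
Then $M_a$ is finitely generated. We show that each domain listed in Theorem A has a good point.

**Products.** Let $a\in\Omega_1$ and $b\in\Omega_2$ be good, and let $f\in H^\infty(\Omega_1\times\Omega_2)$. By the Cauchy estimates, $w\mapsto f(\cdot,w)$ is a bounded holomorphic map into $H^\infty(\Omega_1)$. Hence $(z,w)\mapsto L_j[f(\cdot,w)](z)$ is bounded and holomorphic. Decomposing the two brackets in
$$f(z,w)-f(a,b)=[f(z,w)-f(a,w)]+[f(a,w)-f(a,b)]$$
shows that $(a,b)$ is good.

**Planar domains.** If $H^\infty(\Omega)=\mathbb C$ there is nothing to prove. Otherwise choose $a$ and $h\in M_a$ with $h'(a)=1$. The operator $Lf=(f-f(a))/(z-a)$ is bounded on $H^\infty(\Omega)$, and $1-Lh\in M_a$. The identity
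$$f-f(a)=h\,Lf+(1-Lh)(f-f(a))$$
shows that $a$ is good.

**Bounded convex domains with $C^2$ boundary.** Every point is good. This is Leibenzon's theorem (see [He]), and we recall the proof. Take $a=0$. Integrating the generator of the semigroup $f\mapsto f(e^{-t}\,\cdot)$ gives
$$f(z)-f(0)=Lf(z)z,\qquad Lf(z)=\int_0^1df(tz)\,dt .$$
By the maximum principle it suffices to bound the covector $Lf(z)$ for $z=s\zeta$, where $\zeta\in\partial\Omega$ and $\frac12\le s<1$.

First, $|Lf(z)\zeta|\le4\|f\|$. Next let $v$ be a unit complex tangent vector at $\zeta$. The domain has inner tangent balls of a fixed radius, and $\zeta$ is uniformly transversal to the boundary. So there is a constant $c>0$ such that $r\zeta+\lambda v\in\Omega$ whenever $0\le r<1$ and $|\lambda|<c\sqrt{1-r}$. The Cauchy estimate gives
$$|Lf(z)v|\le\int_0^1\frac{\|f\|\,dt}{c\sqrt{1-t}}=\frac{2\|f\|}{c}.$$
By uniform transversality, these two estimates bound $Lf(z)$.

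**Bounded domains with $C^2$ boundary.** Let $n\ge2$. We reduce to the convex case by a standard $\bar\partial$-localisation.

After a dilation and a unitary change of variables, $\Omega$ lies in the unit ball and $(1,0,\dots,0)\in\partial\Omega$. Use the real coordinates $x=1-\operatorname{Re}z_1$ and $y=(\operatorname{Im}z_1,z_2,\dots,z_n)$. On $\Omega$ we have $q(y):=|y|^2/2<x<2$.

In a small box $\{|y|<\delta,\ |x|<\delta'\}$ the domain is $\{x>\phi(y)\}$, where $\phi$ is $C^2$, $\phi(0)=0$, $d\phi(0)=0$ and $q\le\phi<\delta'$. After shrinking $\delta$, the Hessian $D^2\phi$ is bounded and at least $\frac12I$.

Choose a smooth cut-off $0\le\chi\le1$, supported in $\{|y|<\delta\}$ and equal to $1$ near $0$, such that $|y||d\chi|+|y|^2|D^2\chi|$ is uniformly small. A slowly varying function of $\log|y|$ will do. Then $\tilde\phi=q+\chi(\phi-q)$ has $D^2\tilde\phi\ge\frac14I$. Put
$$\Omega'=\{\tilde\phi(y)-x+\max(x-2,0)^3<0\}.$$
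This is a bounded convex $C^2$ domain. It is strongly convex: the Hessian of the defining function is positive definite where $x>2$, and where $x\le2$ every non-zero tangent vector has non-zero $y$-component. Moreover $\Omega\subset\Omega'$, and the two domains coincide on $\{x<3\varepsilon\}$ for some $\varepsilon>0$.

On such a domain $\Omega'$ there is a linear operator $S$, bounded for the supremum norms, with $\bar\partial S\omega=\omega$ for all bounded smooth $\bar\partial$-closed $(0,1)$-forms $\omega$ [HL, Chapters 2–3]. (The case of forms continuous on the closure implies this, by dilating and taking a weak\* limit along an ultrafilter.)

Choose $a\in\Omega$ with $x(a)<\varepsilon/2$. Choose a smooth function $\theta(x)$ equal to $1$ for $x\le\varepsilon$ and to $0$ for $x\ge2\varepsilon$. For $f\in H^\infty(\Omega)$, extend $\theta f$ by zero to $\Omega'$ and put
$$\omega=\frac{\bar\partial(\theta f)}{z_1-a_1},\qquad F=\theta f-(z_1-a_1)S\omega,\qquad H=S\omega+\frac{(1-\theta)f}{z_1-a_1}.$$
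Then $F\in H^\infty(\Omega')$ and $H\in H^\infty(\Omega)$ depend linearly and boundedly on $f$. We have $F(a)=f(a)$, and $f=F+(z_1-a_1)H$ on $\Omega$. Since $a$ is good for $\Omega'$, it is good for $\Omega$. This completes the proof of Theorem A. ∎

## 4. Proof of Theorem B

Write $D=\mathbb D^2$. In this section a *line* is a complex line in $\mathbb C^2$ that is horizontal ($z_2$ constant) or vertical ($z_1$ constant). A *disc* is a closed round disc of positive radius in a line. For a subset $E$ of a line, $E^\circ$ denotes its interior in that line.

### 4.1. Attaching pieces of lines

Let $K\subset D$ be compact and polynomially convex. A *piece* is a polynomially convex compact set $E\subset D$ that lies in a line $L$, has $E^\circ\ne\emptyset$, and satisfies either $E\cap K=\emptyset$ or $K\cap L\subset E^\circ$.

A finite family $\mathcal E$ of pieces is *admissible* if different pieces in the same line are disjoint. Put $K_{\mathcal E}=K\cup\bigcup\mathcal E$.

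**Lemma 4.1.** *Let $\mathcal E$ be admissible.*

*(a) $K_{\mathcal E}$ is polynomially convex.*

*(b) Let $\Phi$ and $\psi_E$, for $E\in\mathcal E$, be polynomial maps $\mathbb C^2\to X$. Suppose that $\psi_E=\Phi$ whenever $E$ meets $K$, and that $\psi_E=\psi_{E'}$ on $E\cap E'$. Then the map $\Psi$ equal to $\Phi$ on $K$ and to $\psi_E$ on $E$ is a uniform limit on $K_{\mathcal E}$ of polynomial maps.*

We call $\psi_E$ the *label* of $E$.

*Proof.* (a) We add the pieces one line at a time. Let $M$ be the polynomially convex set obtained so far. Let $L=\{\ell=0\}$ be the next line, with $\ell$ affine, and let $M'$ be the union of $M$ and the pieces in $L$.

The set $M'\cap L$ is the union of these pieces, $K\cap L$ and a finite set. So it is a finite disjoint union of polynomially convex planar compact sets, and is therefore polynomially convex.

Let $p\in N:=\widehat{M'}\setminus M$, where the hat denotes the polynomial hull. Choose a polynomial $q$ with $q(p)=1>\max_M|q|$. Then $\ell q^k\to0$ uniformly on $M'$, so $\ell(p)=0$. Thus $N\subset L$, and the boundary $\partial N$ of $N$ relative to $\widehat{M'}$ lies in $M\cap L$.

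Rossi's local maximum principle [Ga, III.8] says that on a relatively open subset $N$ of $\widehat{M'}$, the modulus of a polynomial is bounded by its supremum on $\partial N\cup(N\cap M')$. Here that set lies in $M'\cap L$. Hence $N\subset\widehat{M'\cap L}\subset M'$.

(b) All the maps take values in one finite-dimensional space, so we may assume they are scalar. Let $Z$ be the union of the lines carrying pieces, and let $\pi$ be the product of their affine equations.

For each line $L\subset Z$, extend $\Psi$ holomorphically to a neighbourhood of $K_{\mathcal E}\cap L$ in $L$. Use $\psi_E$ near each piece $E\subset L$, use $\Phi$ near $K\cap L$, and use a constant near each of the finitely many remaining points.

Take a Stein neighbourhood $V$ of $K_{\mathcal E}$ so small that these extensions are defined on $V\cap L$ and every crossing point of $Z$ in $V$ belongs to $K_{\mathcal E}$. At a crossing exactly two lines meet, and the two extensions agree there. Functions $\alpha(z_1)$ and $\beta(z_2)$ with common value $c$ at the crossing are restrictions of $\alpha+\beta-c$. So we have a holomorphic function on the analytic set $Z\cap V$. By Cartan's theorem it extends to a holomorphic function $F$ on $V$.

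The quotient $(\Phi-F)/\pi$ is holomorphic near $K$. Approximate it on $K$ by a polynomial $r$. Then $F+\pi r$ equals $\Psi$ on the pieces and approximates $\Psi$ on $K$. By (a) and the Oka–Weil theorem, $F+\pi r$ is a uniform limit of polynomials on $K_{\mathcal E}$. ∎

### 4.2. Finitely many discs force approximate extension

**Lemma 4.2.** *Let $M\subset D$ be compact and polynomially convex. Let $\Delta_1,\dots,\Delta_m\subset D$ be discs with centres $p_i$ and $\Delta_i\cap M\subset\{p_i\}$. Fix $\eta>0$ and finitely many forbidden lines.*

*There is a finite family of discs in $D\setminus M$, lying in distinct non-forbidden lines, with the following property. If a function $f:D\to\overline{\mathbb D}$ is holomorphic inside each of these discs and inside each $\Delta_i$, then some $g\in\mathcal B(D)$ satisfies $|f(p_i)-g(p_i)|<\eta$ for all $i$.*

*Proof.* Cover $D\setminus M$ by countably many open bidiscs $P_j=\alpha_j\times\beta_j$ with closures in $D\setminus M$. Choose countable dense sets $S_j\subset\alpha_j$ and $T_j\subset\beta_j$ so that all the discs
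$$\{s\}\times\bar\beta_j\quad(s\in S_j),\qquad\bar\alpha_j\times\{t\}\quad(t\in T_j)$$
lie in distinct non-forbidden lines. Enumerate these discs as $E_1,E_2,\dots$, and put
$$\Gamma_j=(S_j\times\beta_j)\cup(\alpha_j\times T_j).$$

Suppose first that $f:D\to\overline{\mathbb D}$ is holomorphic inside every $E_k$ and every $\Delta_i$. Compare $f(s,t)$ with $f(s',t')$ through $f(s',t)$. The Cauchy estimates show that $f$ is Lipschitz on the part of $S_j\times T_j$ in any smaller concentric bidisc. Hence $f|_{S_j\times T_j}$ extends to a continuous function $g_j$ on $P_j$, and $g_j=f$ on $\Gamma_j$. Each slice of $g_j$ is a locally uniform limit of holomorphic slices. So $g_j\in\mathcal B(P_j)$.

The set $\Gamma_j\cap\Gamma_k$ is dense in $P_j\cap P_k$, since it contains all points of $S_j\times T_k$ in this intersection. Therefore the $g_j$ define one function in $\mathcal B(D\setminus M)$.

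By polynomial convexity, $\mathbb C^2\setminus M$ has no bounded component, so $D\setminus M$ is connected. Hartogs' extension theorem and the maximum principle give an extension $g\in\mathcal B(D)$. The set $\bigcup_j\Gamma_j$ meets each $\Delta_i^\circ$ in a dense subset. Hence $f(p_i)=g(p_i)$.

Now let $\mathcal F_N$ be the set of functions $f:D\to\overline{\mathbb D}$ that are holomorphic inside $E_1,\dots,E_N$ and the $\Delta_i$, and satisfy
$$\max_i|f(p_i)-g(p_i)|\ge\eta\quad\text{for every }g\in\mathcal B(D).$$
By Montel's theorem these are closed subsets of the compact product $\overline{\mathbb D}^{\,D}$. They decrease, and we have just shown that their intersection is empty. So some $\mathcal F_N$ is empty, and $E_1,\dots,E_N$ is the required family. ∎

### 4.3. The main step

**Lemma 4.3.** *Let $K\subset D$ be compact and polynomially convex, and let $\Phi:\mathbb C^2\to X$ be a polynomial map with $\Phi(K)\subset U$. Let $Q\subset K$ be finite and non-empty, and let $\varepsilon>0$.*

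*There are a polynomially convex compact set $K'\subset D$ with $K\subset\operatorname{int}K'$ and a polynomial map $\Phi'$ such that:*

*(i) $\Phi'(K')\subset U$, and $\|\Phi'-\Phi\|<\varepsilon$ on $K$;*

*(ii) for every $f\in\mathcal B(\operatorname{int}K')$ there is $g\in\mathcal B(D\times U)$ with $|f(q)-g(q,\Phi(q))|<\varepsilon$ for all $q\in Q$.*

*Proof.* **Step 1: pieces through $Q$.** Let $L_1,\dots,L_r$ be the horizontal lines meeting $Q$. Choose polynomially convex compact sets
$$\Lambda_i\subset L_i\cap D\cap\Phi^{-1}(U)\quad\text{with}\quad K\cap L_i\subset\Lambda_i^\circ .$$
Put $\Lambda=\bigcup\Lambda_i$ and $\Lambda^\circ=\bigcup\Lambda_i^\circ$. No component of $\Lambda^\circ$ lies in $K$, since such a component would be both open and compact in a line.

**Step 2: relations that encode holomorphy on $D\times U$.** Let $\mathcal S$ be the set of maps $\psi(z)=x+z_1v$, with $x,v\in X$, such that $\psi(\overline D)\subset U$. We identify a point of $U$ with the corresponding constant map.

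Consider the product $\mathcal B(\Lambda^\circ)\times\mathcal B(D)^{\mathcal S}$, which is compact for pointwise convergence. Its elements are tuples $(f_0,(g_\psi)_{\psi\in\mathcal S})$. Consider the following relations:

- (R1) $f_0(p)=g_{\Phi(p)}(p)$, for $p\in\Lambda^\circ\setminus K$.
- (R2) $g_\psi(p)=g_{\psi(p)}(p)$, for non-constant $\psi\in\mathcal S$ and $p\in D\setminus(K\cup\Lambda)$.

*Claim.* If a tuple satisfies all these relations, then $g(z,x):=g_x(z)$ belongs to $\mathcal B(D\times U)$, and $f_0(p)=g(p,\Phi(p))$ on $\Lambda^\circ$.

Fix $\psi$ and $z_1$. The value $\psi(z)$ does not depend on $z_2$, and (R2) applies when $|z_2|$ is close to $1$. The identity theorem in $z_2$ gives
$$g(z,\psi(z))=g_\psi(z)\qquad(z\in D,\ \psi\in\mathcal S).\tag{2}$$

Fix $(z^0,x^0)\in D\times U$ and a finite-dimensional subspace $X_0\subset X$. Choose a basis $v_1,\dots,v_d$ of $X_0$ consisting of sufficiently short vectors. For $(z,x)$ near $(z^0,x^0)$, the maps $w\mapsto x+(w_1-z_1)v_i$ belong to $\mathcal S$. By (2), near $(z^0,x^0)$ the function $g$ is holomorphic in each of the directions
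$$(e_1,0),\ (e_2,0),\ (e_1,v_1),\dots,(e_1,v_d).$$
These form a basis of $\mathbb C^2\times X_0$. By Hartogs' theorem on separate holomorphy, $g$ is holomorphic on finite-dimensional slices. Being bounded, it is holomorphic.

Finally, (R1) and the identity theorem on each component of $\Lambda^\circ$ give $f_0(p)=g(p,\Phi(p))$. This proves the Claim.

**Step 3: reduction to finitely many relations.** Call a tuple *bad* if no $g\in\mathcal B(D\times U)$ satisfies $|f_0(q)-g(q,\Phi(q))|<\varepsilon$ for all $q\in Q$. The bad tuples form a closed set, and none of them satisfies all the relations. By compactness there are finitely many relations and $\eta>0$ such that no bad tuple satisfies all of them with error at most $3\eta$.

Different relations (R1) involve different points $p$, and these points lie in $\Lambda$. In a relation (R2) we may move $p$ slightly in the $z_2$-direction without changing $\psi(p)$. By (1), a sufficiently small move changes the error by at most $\eta$, uniformly over all tuples.

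We thus obtain finitely many relations, *at pairwise distinct points*, such that
$$\text{a tuple satisfying them with error at most }2\eta\text{ is not bad.}\tag{3}$$

**Step 4: realising the relations by discs.** Give each $\Lambda_i$ the label $\Phi$. At the point $p$ of each chosen relation, place small discs centred at $p$, called *stubs*:

- for (R1), a vertical stub with the constant label $\Phi(p)$;
- for (R2), a horizontal stub with label $\psi$ and a vertical stub with the constant label $\psi(p)$.

Take the stubs so small that they lie in $D\setminus K$, that stubs with different centres are disjoint, and that each stub meets $\Lambda$ at most in its centre. Together with the $\Lambda_i$ they form an admissible family, and the labels agree at all intersection points.

Let $\psi^1,\dots,\psi^s\in\mathcal S$ be the distinct labels of the stubs. For $j=1,\dots,s$ in turn, proceed as follows.

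Let $M$ be the union of $K$ and all pieces constructed so far, except the stubs labelled $\psi^j$. It is polynomially convex by Lemma 4.1(a). Each stub labelled $\psi^j$ meets $M$ at most in its centre, because it belonged to the set $M$ of every earlier round and so was avoided by the discs added then. Apply Lemma 4.2 to $M$, these stubs and $\eta$, forbidding all lines used so far. Add the resulting discs, with label $\psi^j$.

The new discs lie in new lines, avoid $K$, and meet only pieces labelled $\psi^j$. So the family stays admissible and the labels stay compatible. Let $\mathcal E$ be the final family.

**Step 5: conclusion.** The map $\Psi$ of Lemma 4.1(b) sends $K_{\mathcal E}$ into a compact subset of $U$. Approximate it by a polynomial map $\Phi'$, within $\varepsilon$ and so closely that $\Phi'(K_{\mathcal E})\subset U$. Let $K'$ be a polynomially convex compact neighbourhood of $K_{\mathcal E}$ in $D\cap(\Phi')^{-1}(U)$. Then (i) holds.

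Let $f\in\mathcal B(\operatorname{int}K')$, extended by zero to $D$. By Lemma 4.2, for each $j$ there is $g_{\psi^j}\in\mathcal B(D)$ within $\eta$ of $f$ at the centres of all stubs labelled $\psi^j$. Put $f_0=f|_{\Lambda^\circ}$, and put $g_\psi=0$ for the remaining $\psi$. In each chosen relation, both sides are within $\eta$ of $f(p)$. By (3) this tuple is not bad, which is (ii). ∎

### 4.4. The induction

Choose a sequence $(x_k)$ that is dense in $U$ and takes each of its values infinitely often. Let $K_1=\frac12\overline D$ and $\Phi_1\equiv x_1$.

Suppose that polynomially convex compact sets $K_j\subset D$ and polynomial maps $\Phi_j$ with $\Phi_j(K_j)\subset U$ have been constructed for $j\le k$. Put
$$d_j=\min\{1,\operatorname{dist}(\Phi_j(K_j),X\setminus U)\},\qquad\varepsilon_k=2^{-k-1}\min_{j\le k}d_j .$$
For each $K_j$, fix a dense sequence once and for all. Let $Q_k$ consist of the first $k$ terms of the sequences for $K_1,\dots,K_k$.

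Choose a finite set $N_k\subset D\setminus K_k$ such that
$$\max_{(1-1/k)\overline D}|h|\le\max_{N_k}|h|+1/k\qquad(h\in\mathcal B(D)).\tag{4}$$
By (1) and the maximum principle, a fine net in a torus $\{|z_1|=|z_2|=r\}$ with $r$ close to $1$ will do.

Add to $K_k$ small disjoint discs in $D\setminus K_k$, centred at the points of $N_k$, and call the result $\tilde K_k$. By Lemma 4.1 it is polynomially convex, and there is a polynomial map $\tilde\Phi_k$ with $\tilde\Phi_k(\tilde K_k)\subset U$ that is within $\varepsilon_k/2$ of $\Phi_k$ on $K_k$ and of $x_k$ on $N_k$.

Apply Lemma 4.3 to $(\tilde K_k,\tilde\Phi_k,Q_k,\varepsilon_k/2)$ to obtain $K_{k+1}$ and $\Phi_{k+1}$. Then
$$\|\Phi_{k+1}-\Phi_k\|<\varepsilon_k\ \text{ on }K_k,\qquad\|\Phi_{k+1}-x_k\|<\varepsilon_k\ \text{ on }N_k\subset K_{k+1}.$$

Put $\Omega=\bigcup_kK_k=\bigcup_k\operatorname{int}K_k$. This open set is exhausted by polynomially convex compact sets, so it is pseudoconvex and Runge. The maps $\Phi_k$ converge locally uniformly to a holomorphic map $\Phi:\Omega\to X$. Since $\sum_{k\ge j}\varepsilon_k\le d_j/2$, we have $\Phi(\Omega)\subset U$. So $C$ is a well-defined contractive algebra homomorphism.

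*$C$ is onto.* Let $f\in\mathcal B(\Omega)$. Lemma 4.3 gives $g_k\in\mathcal B(D\times U)$ with
$$|f(q)-g_k(q,\tilde\Phi_k(q))|<\varepsilon_k\qquad(q\in Q_k).$$
Let $g$ be a pointwise cluster point of $(g_k)$. The sets $Q_k$ increase and $\tilde\Phi_k(q)\to\Phi(q)$. So (1) gives $f(q)=g(q,\Phi(q))$ on the dense set $\bigcup Q_k$. Hence $f=Cg$.

*$C$ is isometric.* Let $g\in\mathcal B(D\times U)$ and $z\in D$, and let $x$ be a term of $(x_k)$. Let $U$ contain the open ball of radius $r$ about $x$. If $x_k=x$, then $\|\Phi-x\|\le2^{-k}$ on $N_k$. For large such $k$, (4) and (1) give
$$|g(z,x)|\le\max_{p\in N_k}|g(p,x)|+\frac1k\le\|Cg\|+\frac{2^{1-k}}r+\frac1k .$$
Letting $k\to\infty$ and using density, we get $\|g\|\le\|Cg\|$.

The algebra $H^\infty(\Omega)\cong H^\infty(D\times U)$ has no non-trivial idempotents, so $\Omega$ is connected.

Finally, $C$ is a continuous bijection between the two unit balls with their compact topologies of pointwise convergence. It is therefore a homeomorphism between them. So $C$ is a homeomorphism for the mixed topologies, and it identifies $G(\Omega)$ with $G(D\times U)$. This proves Theorem B. ∎

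## 5. Proof of Theorem C, and further consequences

Write $B_X$ for the open unit ball of $X$. The transfer of polynomials in the next lemma is due to Lassalle and Zalduendo [LZ] and to Cabello Sánchez, Castillo and García [CCG].

**Lemma 5.1.** *If $X$ and $Z$ are commutative $C^*$-algebras with isometric duals, then $H^\infty(B_X)$ and $H^\infty(B_Z)$ are linearly isometric.*

*Proof.* We use two known facts.

First, every operator $X\to X^*$ is weakly compact. Consequently every bounded symmetric multilinear form on $X$ has a unique separately weak\* continuous extension to $X^{**}$, and this extension is bounded and symmetric [ACG, §8].

Second, the resulting Aron–Berner extension of any continuous polynomial $P$, homogeneous or not, has the same supremum norm on $B_{X^{**}}$ as $P$ has on $B_X$ [DG].

The adjoint of an isometry between $X^*$ and $Z^*$ is an isometry between the biduals that is also a weak\* homeomorphism. Extend a polynomial to $X^{**}$, transport it to $Z^{**}$, and restrict it to $Z$. By the two facts, this defines a linear bijection $T$ from the continuous polynomials on $X$ onto those on $Z$. It preserves degrees of homogeneity and supremum norms on the unit balls.

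The rotation group $R_\theta f=f(e^{i\theta}\,\cdot)$ is isometric on $H^\infty(B_X)$ and strongly continuous in the mixed topology. Let $f\in H^\infty(B_X)$ have Taylor series $\sum P_k$. Averaging $R_\theta f$ against characters and against Fejér kernels gives
$$\|P_k\|\le\|f\|,\qquad\Bigl\|\sum_{k\le N}\bigl(1-\tfrac k{N+1}\bigr)P_k\Bigr\|\le\|f\| .$$
The same bounds hold with $TP_k$ in place of $P_k$. The first shows that $Tf:=\sum TP_k$ is holomorphic on $B_Z$. The second shows that $\|Tf\|\le\|f\|$. The same construction applied to $T^{-1}$ gives a contractive inverse. ∎

**Proof of Theorem C.** Put
$$X=\ell_\infty^n\oplus_\infty C[0,1],\qquad Z=X\oplus_\infty c_0(\Gamma),$$
where $\Gamma$ has the cardinality of the continuum. Splitting measures into continuous and atomic parts shows that $X^*$ and $Z^*$ are both isometric to $M_c[0,1]\oplus_1\ell_1(\Gamma)$. Here $M_c[0,1]$ is the space of continuous measures.

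Let $\Omega_0\subset\mathbb C^2$ be given by Theorem B for $U=B_{C[0,1]}$, and put $\Omega=\Omega_0\times\mathbb D^{n-2}$. The space $H^\infty(\Omega)$ is isometrically the space of bounded holomorphic maps $\mathbb D^{n-2}\to H^\infty(\Omega_0)$. Theorem B and Lemma 5.1 give isometries
$$H^\infty(\Omega)\cong H^\infty(\mathbb D^n\times U)=H^\infty(B_X)\cong H^\infty(B_Z)=G(B_Z)^* .$$
Testing on linear functionals gives $\|\delta_x-\delta_y\|\ge\|x-y\|$ for $x,y\in B_Z$. Since $Z$ is non-separable, so is $G(B_Z)$. On the other hand, $G(\Omega)$ is separable. ∎

By Theorem A, no ideal $M_a$ of this $H^\infty(\Omega)$ is finitely generated.

For the disc, Bourgain [B1, B2] proved that $H^\infty$ is a Grothendieck space with the Dunford–Pettis property. By Lotz's theorem [Lo], every norm-strongly continuous semigroup on it therefore has a bounded generator. All of this can fail in $\mathbb C^2$.

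**Corollary 5.2.** *Each of the following holds for some bounded pseudoconvex domain $\Omega\subset\mathbb C^2$.*

*(a) $H^\infty(\Omega)$ is isometrically isomorphic, as an algebra, to the algebra $\mathscr H^\infty$ of bounded Dirichlet series on the right half-plane.*

*(b) Neither $H^\infty(\Omega)$ nor $G(\Omega)$ has the approximation property. Moreover, $H^\infty(\Omega)$ is not a Grothendieck space, fails the Dunford–Pettis property, and carries a norm-strongly continuous semigroup with unbounded generator.*

*Proof.* (a) Take $U=B_{c_0}$. Then $D\times U$ is linearly equivalent to $B_{c_0}$, and $H^\infty(B_{c_0})\cong\mathscr H^\infty$ by [HLS].

(b) Take $U=B_X$ with $X=c_0\oplus\ell_2\oplus E$, where $E$ is a separable complex Banach space without the approximation property [En]. Define bounded operators $J:X\to G(D\times U)$ and $\iota:X^*\to H^\infty(D\times U)$ by
$$(Jx)(g)=\frac d{d\lambda}\,g(0,\lambda x)\Big|_{\lambda=0},\qquad(\iota x^*)(z,x)=x^*(x).$$
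Since $\iota^*\delta_{(z,x)}=x$, the adjoint $\iota^*$ maps $G(D\times U)$ into $X$. Also $\iota^*J=\mathrm{id}_X$. By Theorem B, $X$ is isomorphic to a complemented subspace of $G(\Omega)$. Hence $X^*=\ell_1\oplus\ell_2\oplus E^*$ is isomorphic to a complemented subspace of $H^\infty(\Omega)$.

The three Banach space properties pass to complemented subspaces. The spaces $E$ and $E^*$ fail the approximation property, $\ell_1$ is not a Grothendieck space, and $\ell_2$ fails the Dunford–Pettis property. For the semigroup, take $\operatorname{diag}(e^{-kt})_{k\ge1}$ on the copy of $\ell_2$ and the identity on a complement. ∎
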